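\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\zz}{\langle z\rangle}

\begin{document}

\title[The Keller--Rubinstein--Sternberg problem]{The Keller--Rubinstein--Sternberg Problem\\ for General Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the sharp interface limit of the system
\[
\partial_tu=\Delta u-\ve^{-2}DF(u),\qquad u:\mathbb T^m\times[0,T]\to\R^N,
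\]
where the two wells of $F$ are compact manifolds. No symmetry or special form of $F$ is assumed. We require that the wells be nondegenerate and be joined by a stable, nondegenerate family of connecting orbits, parametrized by their ends. For well-prepared data we prove convergence, with an expansion to any order, as long as the limit is smooth. In the limit the interface moves by mean curvature, the phases are harmonic map heat flows, and their traces are the ends of an orbit and satisfy a flux balance.

The hypothesis holds for an open and dense set of potentials with any given wells. It also holds for the $O(n)$ model of Fei, Lin, Wang and Zhang, and for the Landau--de Gennes and radial models. The proof has two ingredients. The first is an expansion with polynomial matching, whose solvability conditions become triangular through cancellations obtained by differentiating the family of orbits. The second is a spectral lower bound which uses neither a spectral gap nor a diagonalization of the linearized operator.
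\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and related results}
The scalar Allen--Cahn equation is the basic diffuse model of a moving phase boundary. Its transition layers converge to mean curvature flow. This has been proved by asymptotic expansions \cite{dMS}, comparison principles \cite{ESS}, geometric measure theory \cite{Il} and relative entropies \cite{FLS}.

Rubinstein, Sternberg and Keller \cite{RSK1,RSK2} considered the system
\begin{equation}\label{eq:main}
\partial_tu^\ve=\Delta u^\ve-\ve^{-2}f(u^\ve),\qquad f=DF,
\end{equation}
for a potential $F\ge0$ on $\R^N$ which vanishes on two disjoint manifolds $\Sigma_\pm$. They predicted that the interface still moves by mean curvature, and that on either side of it $u^\ve$ tends to a harmonic map heat flow into $\Sigma_\pm$. To justify this, together with the conditions coupling the two flows, is the Keller--Rubinstein--Sternberg problem. For the static problem, Lin, Pan and Wang \cite{LPW} found that the traces on the interface are the ends of a minimal connecting orbit; see also \cite{LW}.

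For wells of positive dimension, the full limit system has been derived only for particular potentials with a large symmetry group. Bronsard and Stoth \cite{BS} treated radial solutions with two concentric circles as wells. Fei, Wang, Zhang and Zhang \cite{FWZZ} treated the isotropic--nematic transition; see also \cite{LL}. The work closest to ours is that of Fei, Lin, Wang and Zhang \cite{FLWZ}, who solved the problem for $F(A)=\frac14|A^{\mathrm T}A-I|^2$, with wells $O^\pm(n)$. Dong and Wang \cite{DW} adapted their method to concentric spheres. For two point wells, general potentials were treated by Moser \cite{Mo}.

A second line of work uses relative entropies. For potentials depending only on the distance to the wells, Liu \cite{Liu} obtained weak harmonic map heat flows and the condition on the traces, but not the condition on the normal derivatives. X.~Wang \cite{W1} recovered a weak form of the latter in the $O(n)$ model, using the conservation laws of that model. He has also proved local well-posedness of the expected limit system for general wells \cite{W2}, where its derivation from \eqref{eq:main} is recorded as open.

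In this paper we give that derivation, under a nondegeneracy condition on the connecting orbits. The condition is generic, and it is also satisfied by the symmetric models above.

\subsection{Presentation of the problem and main results}
Let $\Omega=\mathbb T^m$, $m\ge2$, let $F\in C^\infty(\R^N)$, and put $H=D^2F$. Throughout we assume:
\begin{itemize}
\item[(H)] $\Sigma_-$ and $\Sigma_+$ are disjoint compact submanifolds of $\R^N$ without boundary. Both $F$ and $f$ vanish on $\Sigma=\Sigma_-\cup\Sigma_+$, and $H(q)$ is positive definite on $(T_q\Sigma)^\perp$ for every $q\in\Sigma$.
\end{itemize}
Thus $H(q)\ge0$ and $\ker H(q)=T_q\Sigma$. We write $P(q)$ for the orthogonal projection onto $T_q\Sigma$.

\begin{Definition}
An \emph{admissible family} consists of a compact submanifold $\Lambda\subset\Sigma_-\times\Sigma_+$ without boundary, possibly a point, and a smooth map $\theta:\R\times\Lambda\to\R^N$. For $p=(p_-,p_+)\in\Lambda$ set $L=L_p=-\partial_z^2+H(\theta(z,p))$. We require:
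\begin{itemize}
\item[(A1)] $\theta''=f(\theta)$, and for some $\alpha_0>0$ the function $\theta-p_\pm$ and all its derivatives in $(z,p)$ are $O(e^{-\alpha_0|z|})$ as $z\to\pm\infty$.
\item[(A2)] (Nondegeneracy.) The space $\cK_p$ of bounded solutions of $L_p\phi=0$ is spanned by $\theta'$ and the functions $J_\zeta=D_p\theta[\zeta]$, $\zeta\in T_p\Lambda$.
\item[(A3)] (Stability.) $\int_\R\phi\cdot L_p\phi\,dz\ge0$ for all $\phi\in C_c^\infty(\R;\R^N)$.
\end{itemize}
\end{Definition}

The functions $\theta'$ and $J_\zeta$ always belong to $\cK_p$, and $J_\zeta(\pm\infty)=\zeta_\pm$. So (A2) just says that $\dim\cK_p=1+\dim\Lambda$. Condition (A3) is automatic for \emph{minimal} connecting orbits, that is, minimizers of $\int_\R(\frac12|\gamma'|^2+F(\gamma))$ among curves from $\Sigma_-$ to $\Sigma_+$.

Let $\Gamma_t$, $0\le t\le T$, be a smooth family of closed embedded hypersurfaces separating $\Omega$ into open sets $\Omega_t^\pm$. Let $d$ be the signed distance to $\Gamma_t$, positive in $\Omega^+_t$, and let $\nu=\nabla d$. Denote the corresponding space-time sets by $\Gamma$ and $Q_\pm$. The sharp interface system for $u_\pm:\overline{Q_\pm}\to\Sigma_\pm$ is
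\begin{subequations}\label{eq:limit}
\begin{align}
&P(u_\pm)(\partial_t-\Delta)u_\pm=0&&\text{in }Q_\pm,\label{eq:heat}\\
&\partial_td=\Delta d&&\text{on }\Gamma,\label{eq:mcf}\\
&p:=(u_-,u_+)\in\Lambda&&\text{on }\Gamma,\label{eq:pair}\\
&\partial_\nu u_+\cdot\eta_+=\partial_\nu u_-\cdot\eta_-\quad\text{for all }\eta\in T_p\Lambda&&\text{on }\Gamma.\label{eq:flux}
\end{align}
\end{subequations}
The first two equations are the harmonic map heat flow and the mean curvature flow.

In the next three theorems, $(\Lambda,\theta)$ is an admissible family and $(\Gamma,u_\pm)$ is a solution of \eqref{eq:limit} on $[0,T]$ with $u_\pm\in C^\infty(\overline{Q_\pm})$. We fix a small $\delta>0$ and extend functions on $\Gamma$ to $\{|d|\le2\delta\}$ as constants along normals. We put
\[
\cN(u)=(\partial_t-\Delta)u+\ve^{-2}f(u).
\]
The first result provides approximate solutions.

\begin{Theorem}\label{thm:approx}
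For every integer $K\ge1$ and all small $\ve$ there is a smooth map $U=U^{\ve,K}$ on $\Omega\times[0,T]$ such that
\[
|\partial_{x,t}^j\cN(U)|\le C_j\ve^{K-j},\qquad|\partial_{x,t}^jU|\le C_j\ve^{-j}\qquad(j\ge0).
\]
Moreover, for some $h_0\in C^\infty(\Gamma)$ we have, uniformly in $Q_\pm$,
\begin{equation}\label{eq:profile}
U=u_\pm+\mathbf 1_{\{|d|\le\delta\}}\Big(\theta\Big(\frac d\ve-h_0,\,p\Big)-p_\pm\Big)+O(\ve).
\end{equation}
\end{Theorem}

The second result bounds the linearized operator from below.

\begin{Theorem}\label{thm:spectral}
Let $U$ be the map constructed for Theorem \ref{thm:approx}. There is $C$ such that for all small $\ve$, all $t\in[0,T]$ and all $\phi\in H^1(\Omega;\R^N)$,
\[
\int_\Omega\big(|\nabla\phi|^2+\ve^{-2}H(U)\phi\cdot\phi\big)\,dx\ge-C\int_\Omega|\phi|^2\,dx .
\]
\end{Theorem}

Together they give the sharp interface limit.

\begin{Theorem}\label{thm:limit}
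Let $K>2+\frac m2$. There are $\ve_0,c_0>0$ with the following property. If $\ve\le\ve_0$ and
\[
\|u^\ve(0)-U(0)\|_{L^\infty}\le1,\qquad e_0:=\|u^\ve(0)-U(0)\|_{L^2}\le c_0\,\ve^{2+m/2},
\]
then the solution of \eqref{eq:main} exists on $[0,T]$, and $\phi=u^\ve-U$ satisfies
\begin{align*}
\|\phi(t)\|_{L^2}&\le C(e_0+\ve^K)&&(0\le t\le T),\\
\ve^{m/2}\|\phi(t)\|_{L^\infty}+\ve^j\|\nabla^j\phi(t)\|_{L^2}&\le C_j(e_0+\ve^K)&&(\ve^2\le t\le T,\ j\ge0).
\end{align*}
In particular $\sup_t\|u^\ve-u_\pm\|_{L^2(\Omega_t^\pm)}\le C\sqrt\ve$, and \eqref{eq:profile} holds for $u^\ve$ when $t\ge\ve^2$.
\end{Theorem}

It remains to say when admissible families exist. Given $\Sigma_\pm$, let $\mathcal F$ be the set of smooth $F\ge0$ which satisfy (H), vanish only on $\Sigma$, and have $\liminf_{|u|\to\infty}F(u)>0$. We give it the topology defined by the distances $\|F-\tilde F\|_{C^k(\R^N)}$, $k\ge0$.

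\begin{Theorem}\label{thm:examples}
{\rm(i)} Every $F\in\mathcal F$ has a minimal connecting orbit. For $F$ in an open and dense subset of $\mathcal F$, every minimal connecting orbit is by itself an admissible family.

{\rm(ii)} The following potentials have admissible families with the indicated $\Lambda$.
\begin{itemize}
\item[(a)] $F(A)=\frac14|A^{\mathrm T}A-I|^2$ on $\R^{n\times n}$, with
\[
\Lambda=\{(A,A(I-2e\otimes e)):A\in O^-(n),\ |e|=1\}.
\]
\item[(b)] $F(u)=W(|u|)$, where $W$ has nondegenerate zero minima at $0<a<b$ and is positive between them, with $\Lambda=\{(ae,be):|e|=1\}$.
\item[(c)] $F(Q)=\frac a2|Q|^2-\frac b3\operatorname{tr}Q^3+\frac c4|Q|^4$ on symmetric traceless $3\times3$ matrices, where $a,b,c>0$ and $b^2=27ac$, with $\Lambda=\{0\}\times\Sigma_+$.
\item[(d)] $F=g(\dist(\cdot,\Sigma)^2)$, where $g$ is smooth, $g(0)=0<g'(0)$, and $g$ is positive on $(0,\infty)$ and constant outside a small neighborhood of $0$. Here $\Lambda$ is the set of minimum points of $|q_+-q_-|^2$ on $\Sigma_-\times\Sigma_+$, assumed to be a submanifold whose tangent spaces are the kernels of the Hessian of this function.
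\end{itemize}
\end{Theorem}

\begin{Remark}
In case (a), condition \eqref{eq:flux} is equivalent to $\partial_\nu A_+=\partial_\nu A_-$ \cite[Section 2.3]{W2}, so we recover the limit of \cite{FLWZ}. That paper requires an initial error of order $\ve^{3[m/2]+6}$ in a weighted $H^{[m/2]+1}$ norm. Here a bounded error of order $\ve^{2+m/2}$ in $L^2$ suffices. Cases (b) and (c) contain the models of \cite{BS,DW} and \cite{FWZZ}. Case (d) concerns smooth potentials of the type studied in \cite{LPW,Liu}, and our limit system includes the flux condition for them. In the generic case (i), $\Lambda$ is a point, \eqref{eq:flux} is void, and \eqref{eq:pair} is a Dirichlet condition for each phase.
\end{Remark}

\begin{Remark}
By \cite[Section 2.1]{W2}, smooth initial data satisfying the compatibility conditions of all orders generate a smooth solution of \eqref{eq:limit} for a short time, for any $\Lambda$ as above. Our proofs do not use this fact.

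We do not treat degenerate families, continua of orbits with the same ends (other than translates), or times past a singularity. The results of \cite{Liu,W1} allow less carefully prepared data and need no smooth bulk solution. In these respects they are not contained in ours.
\end{Remark}

\subsection{Main difficulties and key ideas}
Like \cite{FLWZ}, we follow the scheme of de Mottoni--Schatzman \cite{dMS} and Alikakos--Bates--Chen \cite{ABC}: approximate solution, spectral bound, error estimate.

\subsubsection{Construction of approximate solutions}
In \cite{FLWZ} the inner profile is matched to the outer solution at every point near $\Gamma$. Off $\Gamma$ the two outer values need not be joined by an orbit. This is repaired there by quasi-minimal connecting orbits, built from the action of $O(n)$, and the linearized operator is then diagonalized explicitly. Neither device is available for a general $F$.

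We return to the classical matching with Taylor polynomials (see \cite{Fi}), so that all ordinary differential equations are posed on $\Gamma$ itself. When the wells have positive dimension, $0$ lies in the essential spectrum of $L$. The solvability conditions then involve non-decaying solutions of $L\phi=0$, and they appear to couple the corrections of the interface and of the phases nonlinearly. Two cancellations (Lemma \ref{lem:cubic}) make the system linear and triangular. They extend the cubic-null identity found by computation in \cite[Section 4.3]{FLWZ}.

\subsubsection{Spectral lower bound}
As in Chen's scalar estimate \cite{Ch}, we split a function on each normal segment into an approximate kernel part and a remainder. There is no spectral gap, but the remainder is still controlled in a homogeneous $H^1$ norm. We bend the non-decaying elements of $\cK_p$ so that they stay tangent to the wells along the outer solution. This produces an error of order $\ve$, where order $\ve^2$ times the squared $L^2$ norm is allowed. The error is acceptable because these functions have squared $L^2$ norm of order $\ve^{-1}$.

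\subsection{Notations}
\begin{itemize}
\item A prime denotes $\partial_z$, and $\zz=1+|z|$. The symbol $[\ve^k]$ extracts the coefficient of $\ve^k$ from a formal series.
\item $\pi$ is the nearest point projection onto $\Sigma$.
\item $\chi_\pm(z)$ are smooth, equal to $1$ for $\pm z\ge1$ and to $0$ for $\pm z\le0$. The smooth cutoff $\chi$ equals $1$ on $[-1,1]$ and is supported in $(-2,2)$.
\item On $\{|d|\le2\delta\}$ we write $x=X(y,t)+r\nu(y,t)$, where $X(\cdot,t):\Gamma_0\to\Gamma_t$ is a smooth parametrization and $r=d$. Functions on $\Gamma$ are functions of $(y,t)$, and $\theta$ stands for $\theta(z,p(y,t))$.
\item We decrease $\alpha_0$ so that $\alpha_0^2$ is smaller than every nonzero eigenvalue of $H(q)$, $q\in\Sigma$. Constants $C,c,\alpha>0$ are independent of $\ve$, $y$ and $t$.
\end{itemize}

\section{Outer expansion}

We fix one sign and omit it, and write $u_0=u_\pm$. Let $E=E_\pm$ be the bundle over $\overline{Q_\pm}$ with fibers $T_{u_0}\Sigma$. For $q\in\Sigma$, Taylor's formula gives
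\[
f(q+n)=H(q)n+B(q,n)[n,n]
\]
with $B$ smooth. Let $H^\dagger(q)$ be the inverse of $H(q)$ on the normal space, extended by zero on $T_q\Sigma$.

Given smooth sections $v_1,v_2,\dots$ of $E$, define formal power series in $\ve$ by
\begin{equation}\label{eq:outer}
\begin{gathered}
q=\pi\Big(u_0+\sum_{k\ge1}\ve^kv_k\Big),\qquad \hat u=q+\ve^2\rho=\sum_{k\ge0}\ve^ku_k,\\
\rho=-H^\dagger(q)R,\qquad R=(\partial_t-\Delta)(q+\ve^2\rho)+\ve^2B(q,\ve^2\rho)[\rho,\rho].
\end{gathered}
\end{equation}
Every occurrence of $\rho$ in $R$ carries a factor $\ve^2$. Hence these relations determine $\rho$ recursively, and $[\ve^j]\rho$ depends only on $v_1,\dots,v_j$. Here and below, dependence on a function includes its derivatives, and dependence on the limit solution is not mentioned.

\begin{Lemma}\label{lem:outer}
We have $u_1=v_1$, and $u_k-v_k$ depends only on $v_1,\dots,v_{k-1}$. There are a smooth endomorphism $Z$ of $E$, and sections $g_j$ depending only on $v_1,\dots,v_{j-1}$, with the following property. If $k\ge0$ and
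\begin{equation}\label{eq:vj}
\mathcal Jv_j:=P(u_0)(\partial_t-\Delta)v_j+Zv_j=g_j
\end{equation}
for $1\le j\le k$, then $\cN(\hat u)=O(\ve^{k+1})$ as a formal series, whatever $v_{k+1},v_{k+2},\dots$ are.
\end{Lemma}

\begin{proof}
The first sentence follows from $D\pi(u_0)=P(u_0)$. Since $HH^\dagger=I-P$,
\[
\cN(\hat u)=R+H(q)\rho=P(q)R.
\]
The coefficient of $\ve^0$ vanishes by \eqref{eq:heat}. Suppose that those of order less than $j$ vanish. As $\cN(\hat u)=P(q)\cN(\hat u)$, the coefficient of $\ve^j$ then equals $P(u_0)[\ve^j](P(q)R)$. This expression involves only $v_1,\dots,v_j$, and $v_j$ enters only through $P(q)(\partial_t-\Delta)q$. So it has the form $\mathcal Jv_j-g_j$, with $Zv=P(u_0)\,DP(u_0)[v]\,(\partial_t-\Delta)u_0$.
\end{proof}

\section{The linearized operator along connecting orbits}

\subsection{Jacobi fields and solvability}
Solutions of $L\phi=0$ will be called \emph{Jacobi fields}. Put $L^\pm=-\partial_z^2+H(p_\pm)$.

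\begin{Lemma}\label{lem:jacobi}
Let $\phi$ be a Jacobi field with $|\phi|\le Ce^{\alpha_0|z|/3}$. Then there are $a_\pm,b_\pm\in T_{p_\pm}\Sigma$ such that $\phi-a_\pm-zb_\pm$ and its first two derivatives are $O(e^{-2\alpha_0|z|/3})$ as $z\to\pm\infty$.
\end{Lemma}

\begin{proof}
By (A1), $L^\pm\phi=O(e^{-2\alpha_0|z|/3})$ as $z\to\pm\infty$. Diagonalize the constant matrix $H(p_\pm)$. For a component in its kernel, integrate twice. A component with eigenvalue $\lambda^2$, $\lambda>\alpha_0$, equals $Ae^{\lambda|z|}+O(e^{-2\alpha_0|z|/3})$ by variation of constants, and the growth bound forces $A=0$.
\end{proof}

Let $\cA$ be the class of smooth functions $w$ on $\R\times\Gamma$ with the following property. There are $\alpha>0$ and polynomials $w^\pm$ in $z$, with coefficients smooth on $\Gamma$, such that $w-w^\pm$ and all its derivatives are $O(e^{-\alpha|z|})$ as $z\to\pm\infty$. This class is closed under products and derivatives, and $w\mapsto w^\pm$ commutes with both.

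Let $G\in\cA$, and let $\mu^\pm$ be polynomials with smooth coefficients such that $L^\pm\mu^\pm=G^\pm$. Put $\mu=\chi_-\mu^-+\chi_+\mu^+$, so that $G-L\mu$ decays exponentially. For $\phi\in\cK_p$ define
\begin{equation}\label{eq:S}
\begin{split}
S(\phi)&=\int_\R(G-L\mu)\cdot\phi\,dz\\
&=\lim_{R\to\infty}\Big\{\int_{-R}^RG\cdot\phi\,dz+(\mu^+)'(R)\cdot\phi(+\infty)-(\mu^-)'(-R)\cdot\phi(-\infty)\Big\}.
\end{split}
\end{equation}
The second line follows by integrating by parts and using Lemma \ref{lem:jacobi}.

\begin{Lemma}\label{lem:solve}
Suppose that $S=0$ on $\cK_p$ at every point of $\Gamma$. Then there are $w\in\cA$ and smooth sections $\xi_\pm$ of $E_\pm|_\Gamma$ such that $Lw=G$ and $w^\pm=\mu^\pm+\xi_\pm$.
\end{Lemma}

\begin{proof}
Let $H^k_\alpha=\{\psi:\cosh(\alpha z)\psi\in H^k(\R)\}$. Choose $\alpha\in(0,\alpha_0/3]$ so small that $G-L\mu\in C^\infty(\Gamma;H^0_\alpha)$. After conjugation by the weight, the coefficients of $L$ converge as $z\to\pm\infty$. The limit operators have symbols $-(i\lambda\mp\alpha)^2+H(p_\pm)$, which are invertible for all real $\lambda$. Patching their inverses gives an inverse modulo compact operators, so $L:H^2_\alpha\to H^0_\alpha$ is Fredholm. The annihilator of its range consists of the Jacobi fields with $e^{-\alpha|z|}\phi\in L^2$. By the equation these are $O(e^{\alpha|z|})$, so Lemma \ref{lem:jacobi} applies to them.

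Now consider the Fredholm operator
\[
\hat L:H^2_\alpha\oplus T_{p_-}\Sigma\oplus T_{p_+}\Sigma\to H^0_\alpha,\qquad
\hat L(\psi,\xi)=L(\psi+\chi_-\xi_-+\chi_+\xi_+).
\]
For $\phi$ as in Lemma \ref{lem:jacobi} we have $\int L(\chi_\pm\xi_\pm)\cdot\phi=\pm\xi_\pm\cdot b_\pm$. Thus $\phi$ annihilates the range of $\hat L$ exactly when $b_\pm=0$, that is, when $\phi\in\cK_p$. By hypothesis, $G-L\mu$ lies in this range.

By Lemma \ref{lem:jacobi}, $\ker\hat L$ is isomorphic to $\cK_p$, whose dimension is constant by (A2). The operator $\hat L$ depends smoothly on $(y,t)$. Hence so does the solution of $\hat L(\psi,\xi)=G-L\mu$ orthogonal to $\ker\hat L$. The equation gives the decay of the higher $z$-derivatives of $\psi$. Take $w=\mu+\psi+\chi_-\xi_-+\chi_+\xi_+$.
\end{proof}

\subsection{Cubic cancellations}

\begin{Lemma}\label{lem:cubic}
Let $\phi_1,\phi_2\in\cK_p$, and let $\omega$ be a Jacobi field of at most linear growth. Then the integrand of
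\[
\mathcal T(\phi_1,\phi_2,\omega)=\int_\R D^3F(\theta)[\phi_1,\phi_2,\omega]\,dz
\]
decays exponentially. The integral vanishes if $\omega$ is bounded, and also if $\phi_1=\theta'$.
\end{Lemma}

\begin{proof}
Differentiating $f=0$ twice along $\Sigma$ shows that $D^2f(p_\pm)$ maps pairs of tangent vectors into the range of $H(p_\pm)$. So $D^3F(p_\pm)$ vanishes on triples of tangent vectors, and the decay follows from Lemma \ref{lem:jacobi}.

By (A2) there is a family $\Theta(z,s)=\theta(z+a(s),p(s))$, defined for $s\in\R^2$ near $0$, with $\Theta=\theta$ and $\partial_{s_i}\Theta=\phi_i$ at $s=0$. Put $\psi=\partial_{s_1}\partial_{s_2}\Theta|_{s=0}$. Differentiating $\Theta''=f(\Theta)$ gives $L\psi=-D^2f(\theta)[\phi_1,\phi_2]$. Hence
\[
\mathcal T(\phi_1,\phi_2,\omega)=\big[\psi'\cdot\omega-\psi\cdot\omega'\big]_{-\infty}^{+\infty}.
\]
By (A1), $\psi$ is bounded and $\psi'$ decays exponentially. If $\omega$ is bounded, then $\omega'$ decays and the right side is zero. If $\phi_1=\theta'$, we may use $\psi=\phi_2'$ instead, as one sees by differentiating $L\phi_2=0$. This $\psi$ decays exponentially, and the right side is again zero.
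\end{proof}

\subsection{A substitute for the spectral gap}
On an interval $I\ni0$ we use the norm
\begin{equation}\label{eq:star}
\|\psi\|_*^2=|\psi(0)|^2+\int_I|\psi'|^2dz,\qquad\text{for which}\quad|\psi(z)|\le\zz^{1/2}\|\psi\|_* .
\end{equation}

\begin{Lemma}\label{lem:compact}
Fix $p\in\Lambda$ and let $V=H(\theta(\cdot,p))$. Let $I_j$ be intervals whose ends tend to $\pm\infty$, or $I_j=\R$. Let $V_j$ be symmetric matrix functions on $I_j$ with $V_j\to V$ locally uniformly and $V_j\ge-Ce^{-\alpha|z|}$. Suppose that
\[
\|\psi_j\|_*=1,\qquad\limsup_{j\to\infty}\int_{I_j}\big(|\psi_j'|^2+V_j\psi_j\cdot\psi_j\big)dz\le0 .
\]
Then a subsequence of $\psi_j$ converges locally uniformly to a nonzero element of $\cK_p$.
\end{Lemma}

\begin{proof}
A subsequence converges to some $\psi$, locally uniformly and weakly in $H^1_{\rm loc}$. By \eqref{eq:star} and dominated convergence, $\int e^{-\alpha|z|}|\psi_j|^2\to\int e^{-\alpha|z|}|\psi|^2$. If $\psi=0$, the hypothesis would give $\int|\psi_j'|^2\to0$ and $\psi_j(0)\to0$, which is impossible. So $\psi\ne0$.

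Let $\mathcal X=\{\varphi:\varphi'\in L^2,\ V\varphi\cdot\varphi\in L^1\}$ and $\mathcal Q(\varphi)=\int(|\varphi'|^2+V\varphi\cdot\varphi)$. Weak lower semicontinuity and Fatou's lemma, applied to $(V_j+Ce^{-\alpha|z|})\psi_j\cdot\psi_j\ge0$, give $\psi\in\mathcal X$ and $\mathcal Q(\psi)\le0$.

Every $\varphi\in\mathcal X$ is $o(|z|^{1/2})$, because $\varphi'\in L^2$. Hence $\mathcal Q(\chi(\cdot/R)\varphi)\to\mathcal Q(\varphi)$ as $R\to\infty$, and $\mathcal Q\ge0$ on $\mathcal X$ by (A3). Thus $\psi$ minimizes $\mathcal Q$ on $\psi+C_c^\infty$, so it is a Jacobi field. Since it is $o(|z|^{1/2})$, it is bounded by Lemma \ref{lem:jacobi}.
\end{proof}

\section{Inner expansion}

\subsection{Formal inner expansion}
By \eqref{eq:mcf}, $\partial_td-\Delta d=rb$ with $b$ smooth. Since $|\nabla r|=1$ and $\nabla r\cdot\nabla y^i=0$, in the coordinates $(r,y,t)$ the heat operator becomes
\[
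-\partial_r^2+b\,r\partial_r+\partial_t-g^{ij}\partial_i\partial_j+b^i\partial_i .
\]
The coefficients are smooth, and $g^{ij}|_{r=0}$ is the inverse metric of $\Gamma_t$. We put
\[
z=\frac r\ve-h(y,t),\qquad h=\sum_{k\ge0}\ve^kh_k,\qquad w=\sum_{k\ge0}\ve^kw_k(z,y,t),\qquad w_0=\theta .
\]
Then $\ve^2\cN(w)=0$ reads
\begin{equation}\label{eq:inner}
-w''+f(w)+\ve^2\mathcal Dw=0,
\end{equation}
where, with all coefficients evaluated at $r=\ve(z+h)$,
\[
\mathcal D=b\,(z+h)\partial_z+D_t-g^{ij}D_iD_j+b^iD_i,\qquad
D_t=\partial_t-(\partial_th)\partial_z,\quad D_i=\partial_i-(\partial_ih)\partial_z .
\]
The order $\ve^0$ of \eqref{eq:inner} holds by (A1). The order $\ve^k$, $k\ge1$, is
\begin{equation}\label{eq:wk}
Lw_k=G_k:=-[\ve^k]f\Big(\sum_{j<k}\ve^jw_j\Big)-[\ve^{k-2}]\mathcal Dw .
\end{equation}
Here $G_1=0$, and $G_k$ depends only on $w_0,\dots,w_{k-1}$ and $h_0,\dots,h_{k-2}$. Expanding $D_iD_j$ shows how the last $h_j$ enters:
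\begin{equation}\label{eq:hk}
[\ve^k]\mathcal Dw=-(\partial_th_k-\Delta_{\Gamma_t}h_k)\theta'+A_k(h_k,\nabla h_k)-\delta_{k0}|\nabla h_0|^2\theta''+\cdots .
\end{equation}
The dots depend only on $w_0,\dots,w_k$ and $h_0,\dots,h_{k-1}$. The expression $A_k$ is linear, with exponentially decaying coefficients. These coefficients involve $h_0$ if $k\ge1$, and no other unknown.

\subsection{Matching conditions}
Define polynomials $\mu_k^\pm$ in $z$ by re-expanding the outer series:
\begin{equation}\label{eq:mu}
\sum_{k\ge0}\ve^k\mu^\pm_k=\sum_{j,l\ge0}\frac{\ve^{j+l}}{l!}(z+h)^l\,\partial_r^lu_j^\pm(0,y,t).
\end{equation}
The matching conditions are
\begin{equation}\label{eq:match}
w_k\in\cA,\qquad w_k^\pm=\mu_k^\pm .
\end{equation}
We have $\deg\mu_k^\pm\le k$, $\mu_0^\pm=p_\pm$ and $\mu_1^\pm=v_1^\pm+(z+h_0)\partial_\nu u_\pm$. By Lemma \ref{lem:outer}, for $k\ge0$,
\begin{align}
\mu^\pm_{k+1}&=v^\pm_{k+1}+h_k\partial_\nu u_\pm+\mathring\mu^\pm_{k+1},\label{eq:mu1}\\
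(\mu^\pm_{k+2})'&=\partial_\nu v^\pm_{k+1}+\big(\text{terms depending only on }v_1,\dots,v_k,\ h_0,\dots,h_k\big),\label{eq:mu2}
\end{align}
where $\mathring\mu_{k+1}^\pm$ depends only on $v_1,\dots,v_k$ and $h_0,\dots,h_{k-1}$.

\begin{Lemma}\label{lem:consistent}
Let $k\ge1$. Suppose that \eqref{eq:vj} holds for $1\le j\le k-2$, and that \eqref{eq:match} holds for indices less than $k$. Then $G_k\in\cA$ and $L^\pm\mu_k^\pm=G_k^\pm$.
\end{Lemma}

\begin{proof}
By the closure properties of $\cA$, we have $G_k\in\cA$, and $G_k^\pm$ is obtained by replacing each $w_j$ in \eqref{eq:wk} by $\mu_j^\pm$. By Lemma \ref{lem:outer}, $\ve^2\cN(\hat u^\pm)=O(\ve^{k+1})$. Substituting $r=\ve(z+h)$ and re-expanding does not lower the order in $\ve$. So, by the chain rule, the series \eqref{eq:mu} solves \eqref{eq:inner} up to $O(\ve^{k+1})$. The coefficient of $\ve^k$ is the asserted identity.
\end{proof}

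In this situation we write $S_k$ for the functional \eqref{eq:S} formed with $G_k$ and $\mu_k^\pm$. By the second line of \eqref{eq:S} and by \eqref{eq:mu1}, it depends only on $w_0,\dots,w_{k-1}$, $v_1,\dots,v_{k-1}$ and $h_0,\dots,h_{k-2}$.

\section{Solving the outer and inner systems}

\subsection{The induction}

\begin{Proposition}\label{prop:induction}
For every $k\ge0$ there are smooth $v_1,\dots,v_k$, $h_0,\dots,h_{k-1}$ and $w_1,\dots,w_k$ such that \eqref{eq:vj}, \eqref{eq:wk} and \eqref{eq:match} hold for all indices up to $k$, and $S_{k+1}=0$.
\end{Proposition}

\begin{proof}
For $k=0$ we have $S_1(\theta')=0$ and $S_1(J_\eta)=\partial_\nu u_+\cdot\eta_+-\partial_\nu u_-\cdot\eta_-$. So $S_1=0$ is exactly the flux condition \eqref{eq:flux}. Assume now the statement for some $k\ge0$. We construct $h_k$, $v_{k+1}$ and $w_{k+1}$.

\smallskip
\emph{Step 1: the form of $w_{k+1}$.}
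The first two terms on the right of \eqref{eq:mu1} are tangent vectors independent of $z$. Hence $L^\pm\mathring\mu^\pm_{k+1}=G_{k+1}^\pm$, and replacing $\mu_{k+1}^\pm$ by $\mathring\mu^\pm_{k+1}$ does not change $S_{k+1}$. Lemma \ref{lem:solve} gives $\mathring w\in\cA$ and $\xi_\pm$, independent of the new unknowns, with
\[
L\mathring w=G_{k+1},\qquad\mathring w^\pm=\mathring\mu_{k+1}^\pm+\xi_\pm .
\]
We impose the constraint
\begin{equation}\label{eq:constraint}
\zeta\in T_p\Lambda,\qquad\text{where}\quad\zeta_\pm:=v^\pm_{k+1}|_\Gamma+h_k\partial_\nu u_\pm-\xi_\pm,
\end{equation}
and set $w_{k+1}=\mathring w+J_\zeta$. For any smooth $h_k$ and $v_{k+1}$ obeying \eqref{eq:constraint}, both \eqref{eq:wk} and \eqref{eq:match} then hold with index $k+1$. By Lemma \ref{lem:consistent}, $S_{k+2}$ is defined.

Put $\omega=w_1$ if $k\ge1$, and $\omega=\mathring w$ if $k=0$. In both cases $\omega$ is a known Jacobi field of at most linear growth. By \eqref{eq:wk},
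\begin{equation}\label{eq:G}
G_{k+2}=-D^2f(\theta)[\omega,J_\zeta]-\tfrac12\delta_{k0}D^2f(\theta)[J_\zeta,J_\zeta]-[\ve^k]\mathcal Dw+\text{known terms}.
\end{equation}

\smallskip
\emph{Step 2: the equation for $h_k$.}
We have $S_{k+2}(\theta')=\int G_{k+2}\cdot\theta'$. By Lemma \ref{lem:cubic}, the two terms of \eqref{eq:G} containing $\zeta$ contribute nothing. Also $\int\theta''\cdot\theta'=0$. By \eqref{eq:hk}, the condition $S_{k+2}(\theta')=0$ therefore becomes
\[
\Big(\int_\R|\theta'|^2dz\Big)(\partial_th_k-\Delta_{\Gamma_t}h_k)-\int_\R A_k(h_k,\nabla h_k)\cdot\theta'\,dz=\text{a known smooth function}.
\]
This is a linear parabolic equation on a closed manifold, and it does not contain $v_{k+1}$. Let $h_k$ be its solution on $[0,T]$ with zero initial value.

\smallskip
\emph{Step 3: the problem for $v_{k+1}$.}
Now $h_k$ is known. Let $\eta\in T_p\Lambda$. By Lemma \ref{lem:cubic}, $\mathcal T(J_\zeta,J_\zeta,J_\eta)=0$. So \eqref{eq:S}, \eqref{eq:mu2} and \eqref{eq:G} give
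\[
S_{k+2}(J_\eta)=\partial_\nu v^+_{k+1}\cdot\eta_+-\partial_\nu v^-_{k+1}\cdot\eta_--\beta(\zeta,\eta)-\ell(\eta).
\]
Here $\beta(\zeta,\eta)=\mathcal T(J_\zeta,J_\eta,\omega)$ is a smooth bilinear form, and the linear form $\ell$ is independent of $v_{k+1}$. To see that $\ell$ is smooth, insert any smooth $v_{k+1}$ obeying \eqref{eq:constraint} and use the first line of \eqref{eq:S}.

The equation $\mathcal Jv_{k+1}=g_{k+1}$, the constraint \eqref{eq:constraint} and the conditions $S_{k+2}(J_\eta)=0$ form a linear transmission problem. By Lemma \ref{lem:transmission} it has a smooth solution on $[0,T]$. With this choice $S_{k+2}$ vanishes on all of $\cK_p$, by (A2).
\end{proof}

\subsection{Proof of Theorem \ref{thm:approx}}
Apply Proposition \ref{prop:induction} with $k=M:=2K+3$, and set all later $v_j$ and $h_j$ equal to zero. Then $h$ is a finite sum, and $z=r/\ve-h$ is a function of $(x,t)$. Extend the $u_k^\pm$ smoothly across $\Gamma$ as $\R^N$-valued maps. In $\overline{Q_\pm}$ define
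\[
u_{\rm out}^\pm=\sum_{k\le M}\ve^ku_k^\pm,\qquad u_{\rm in}=\sum_{k\le M}\ve^kw_k,\qquad
U=u_{\rm out}^\pm+\chi\Big(\frac d{\sqrt\ve}\Big)(u_{\rm in}-u_{\rm out}^\pm).
\]
Near $\Gamma$ we have $U=u_{\rm in}$, so $U$ is smooth. By Lemma \ref{lem:outer}, $\cN(u_{\rm out}^\pm)=O(\ve^{M-1})$ with all derivatives.

Let $|r|\le2\sqrt\ve$, so that $\ve\zz\le C\sqrt\ve$. Hold $(z,y,t)$ fixed, and regard the left side of \eqref{eq:inner}, evaluated at $u_{\rm in}$, as a function of $\ve$. Its Taylor coefficients vanish up to order $M$. The functions $w_k$, $zw_k'$ and their derivatives are $O(\zz^k)$. Hence its $\ve$-derivative of order $M+1$ is $O(\zz^{M+1})$ on $[0,\ve]$. The same reasoning applies to \eqref{eq:mu}. Since $(M+1)/2=K+2$, we obtain
\[
\ve^2\cN(u_{\rm in})=O(\ve^{K+2}),\qquad u^\pm_{\rm out}-\sum_{k\le M}\ve^k\mu_k^\pm=O(\ve^{K+2}).
\]
These bounds also hold for derivatives in $(z,y,t)$. Each derivative in $(x,t)$ costs at most a factor $\ve^{-1}$.

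For $\pm r\ge\sqrt\ve$, the differences $w_k-\mu_k^\pm$ are $O(e^{-c/\sqrt\ve})$. Thus $u_{\rm in}-u^\pm_{\rm out}=O(\ve^{K+2})$ in the gluing region. The bounds on $\cN(U)$ and on $U$ follow. We also obtain
\begin{equation}\label{eq:structure}
U=u_\pm+\ve v_1^\pm+(\theta-p_\pm)+\ve(w_1-\mu_1^\pm)+O(\ve^2)\qquad\text{for }0\le\pm r\le2\delta,
\end{equation}
and $U=u_\pm+\ve v_1^\pm+O(\ve^2)$ for $\pm d\ge\delta/2$. As $h=h_0+O(\ve)$, this implies \eqref{eq:profile}. \qed

\section{Spectral lower bound for the linearized operator}

In this section we prove Theorem \ref{thm:spectral}.

\subsection{Reduction to an interval}
Put $q_\pm=\pi(u_\pm+\ve v_1^\pm)$. Since $v_1^\pm$ is tangent, $q_\pm=u_\pm+\ve v_1^\pm+O(\ve^2)$. For $|d|\ge\delta/2$ we thus have $U=q_\pm+O(\ve^2)$, and so $H(U)\ge-C\ve^2$.

Choose $\chi_1^2+\chi_2^2=1$, with $\chi_1$ supported in $\{|d|<\delta\}$ and $\chi_2$ in $\{|d|>\delta/2\}$. The localization identity
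\[
|\nabla\phi|^2=\sum_i|\nabla(\chi_i\phi)|^2-\sum_i|\nabla\chi_i|^2|\phi|^2
\]
reduces the theorem to functions supported in $\{|d|<\delta\}$. For these we use $|\nabla\phi|\ge|\partial_r\phi|$. Write $dx=\jmath^2\,dr\,dy$ with $\jmath>0$ smooth. Then
\[
\int|\partial_r\phi|^2\jmath^2\,dr=\int\Big(|\partial_r(\jmath\phi)|^2+\frac{\partial_r^2\jmath}{\jmath}|\jmath\phi|^2\Big)dr,
\]
so the Jacobian costs only a bounded potential.

Fix $(y,t)$ and use the variable $z$ on $I=\{z:\ve|z+h|<\delta\}$, an interval of length $2\delta/\ve$. With a constant $C_1$ to be chosen, set
\[
V=H(\theta),\qquad V_\ve=H(U)+C_1\ve^2,\qquad\cB(\phi,\psi)=\int_I(\phi'\cdot\psi'+V_\ve\phi\cdot\psi)\,dz .
\]
It suffices to prove, uniformly in $(y,t)$, that
\begin{equation}\label{eq:1d}
\cB(\phi,\phi)\ge-C\ve^2\|\phi\|_{L^2(I)}^2\qquad\text{for }\phi\in H^1(I).
\end{equation}

Extend $q_\pm$ to $\pm r<0$ by its value at $r=0$, and let $q(z)=q_\pm$ for $\pm z>0$. On each of these two half-intervals, $q$ is Lipschitz with values in $\Sigma_\pm$, and
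\begin{equation}\label{eq:q}
|q'|\le C\ve,\qquad|q-p_\pm|\le C\ve\zz .
\end{equation}
From \eqref{eq:structure} and $u_\pm+\ve v_1^\pm=p_\pm+\ve\mu_1^\pm+O(\ve^2\zz^2)$ we get
\begin{align}
U&=\theta+\ve w_1+O(\ve^2\zz^2),\label{eq:near}\\
U&=q+(\theta-p_\pm)+O(\ve e^{-\alpha|z|}+\ve^2)\qquad(\pm z>0).\label{eq:far}
\end{align}
On the bounded range of $z$ where $r$ and $z$ have opposite signs, \eqref{eq:far} follows from \eqref{eq:q} and \eqref{eq:near}. As $H(q)\ge0$, we can fix $C_1$ so that
\begin{equation}\label{eq:Vlower}
V_\ve\ge-Ce^{-\alpha|z|}.
\end{equation}

\subsection{Approximate Jacobi fields}
For $\zeta\in T_p\Lambda$ define
\[
Y_\zeta=J_\zeta+\sum_\pm\chi_\pm\big(P(q)-P(p_\pm)\big)\zeta_\pm .
\]
By \eqref{eq:q},
\begin{equation}\label{eq:YJ}
|Y_\zeta-J_\zeta|\le C\ve\zz|\zeta|,\qquad|Y_\zeta'-J_\zeta'|\le C\ve|\zeta| .
\end{equation}
Consequently $\|Y_\zeta\|_{L^\infty}+\|Y_\zeta'\|_{L^1}+\|Y_\zeta\|_*\le C|\zeta|$.

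\begin{Lemma}\label{lem:errors}
For $\zeta\in T_p\Lambda$ and $\psi\in H^1(I)$,
\begin{gather}
|\cB(Y_\zeta,Y_\zeta)|\le C\ve|\zeta|^2,\qquad|\cB(Y_\zeta,\psi)|\le C\sqrt\ve\,|\zeta|\,\|\psi\|_*,\label{eq:BY}\\
|\cB(\theta',\theta')|\le C\ve^2,\qquad|\cB(\theta',Y_\zeta)|\le C\ve^2|\zeta|,\qquad|\cB(\theta',\psi)|\le C\ve\|\psi\|_* .\label{eq:Btheta}
\end{gather}
\end{Lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:VY}
|V_\ve Y_\zeta-VJ_\zeta|\le C\big(\ve\zz e^{-\alpha|z|}+\ve^2\big)|\zeta| .
\end{equation}
For $|z|\le1$ this follows from \eqref{eq:near} and \eqref{eq:YJ}. Fix $z$ with $\pm z\ge1$, and put $\vartheta=\theta(z)-p_\pm$ and $\iota=J_\zeta(z)-\zeta_\pm$. For $s\in\Sigma_\pm$ let
\[
\Xi(s)=H(s+\vartheta)\big(\iota+P(s)\zeta_\pm\big)=H(s+\vartheta)\iota+\big(H(s+\vartheta)-H(s)\big)P(s)\zeta_\pm,
\]
where we used $H(s)P(s)=0$. The second form shows that $\Xi$ is Lipschitz on $\Sigma_\pm$ with constant $Ce^{-\alpha|z|}|\zeta|$. We have $VJ_\zeta=\Xi(p_\pm)$. By \eqref{eq:far},
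\[
V_\ve Y_\zeta=\Xi(q(z))+O(\ve e^{-\alpha|z|}+\ve^2)|\zeta|.
\]
Now \eqref{eq:q} gives \eqref{eq:VY}.

Since $LJ_\zeta=0$,
\[
\cB(Y_\zeta,\psi)=\big[J_\zeta'\cdot\psi\big]_{\partial I}+\int_I\big((Y_\zeta-J_\zeta)'\cdot\psi'+(V_\ve Y_\zeta-VJ_\zeta)\cdot\psi\big)dz .
\]
The boundary term is $O(e^{-c/\ve})|\zeta|\|\psi\|_*$. By \eqref{eq:star}, \eqref{eq:YJ} and \eqref{eq:VY},
\[
|\cB(Y_\zeta,\psi)|\le C|\zeta|\big(\ve\|\psi'\|_{L^1(I)}+\ve\|\psi\|_*+\ve^2\|\psi\|_{L^1(I)}\big).
\]
Taking $\psi=Y_\zeta$ gives the first bound in \eqref{eq:BY}. The second follows from $\|\psi'\|_{L^1}\le C\ve^{-1/2}\|\psi\|_*$ and $\|\psi\|_{L^1}\le C\ve^{-3/2}\|\psi\|_*$.

In the same way, $L\theta'=0$, \eqref{eq:near} and the decay of $\theta'$ give
\[
\cB(\theta',\psi)=\ve\int_ID^3F(\theta)[\theta',\psi,w_1]\,dz+O(\ve^2)\|\psi\|_* .
\]
This proves the last bound in \eqref{eq:Btheta}. If $\psi$ is $\theta'$ or $J_\zeta$, the integral over $\R$ vanishes by Lemma \ref{lem:cubic}, so the integral over $I$ is exponentially small. By \eqref{eq:YJ}, replacing $J_\zeta$ by $Y_\zeta$ changes it by $O(\ve)|\zeta|$. This proves the other two bounds.
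\end{proof}

\subsection{Coercivity on a complement}

\begin{Lemma}\label{lem:coercive}
There is $c_1>0$ such that for small $\ve$, all $(y,t)$, and all $\psi\in H^1(I)$ orthogonal to $\cK_p$ in $L^2(-1,1)$, we have $\cB(\psi,\psi)\ge c_1\|\psi\|_*^2$.
\end{Lemma}

\begin{proof}
Otherwise there are $\ve_j\to0$, $(y_j,t_j)\to(y,t)$ and such functions $\psi_j$, with $\|\psi_j\|_*=1$ and $\limsup\cB(\psi_j,\psi_j)\le0$. By \eqref{eq:near} and \eqref{eq:Vlower}, Lemma \ref{lem:compact} applies and yields a nonzero limit $\psi\in\cK_{p(y,t)}$. By (A2), $\cK_p$ depends continuously on $p$. Hence $\psi$ is orthogonal to itself in $L^2(-1,1)$. A Jacobi field vanishing on an interval is zero, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:spectral}}
Consider the map sending $(a,\zeta)$ to the $L^2(-1,1)$-projection of $a\theta'+Y_\zeta$ onto $\cK_p$. By (A2) and \eqref{eq:YJ}, it differs by $O(\ve)$ from an isomorphism with uniformly bounded inverse. So every $\phi\in H^1(I)$ can be written as
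\begin{equation}\label{eq:split}
\phi=a\theta'+Y_\zeta+\psi,\qquad|a|\le C\|\phi\|_{L^2(-1,1)},
\end{equation}
with $\psi$ as in Lemma \ref{lem:coercive}. Lemmas \ref{lem:errors} and \ref{lem:coercive} and Young's inequality give
\begin{equation}\label{eq:almost}
\cB(\phi,\phi)\ge\frac{c_1}2\|\psi\|_*^2-C\ve^2a^2-C\ve|\zeta|^2 .
\end{equation}

It remains to estimate $\ve|\zeta|^2$. Let $\gamma>0$ be small and put $R=\gamma/\ve$. For $\ve$ small, depending on $\gamma$, the intervals $R\le\pm z\le2R$ lie in $I$. On them, by \eqref{eq:YJ} and \eqref{eq:star},
\[
|Y_\zeta-\zeta_\pm|\le C\gamma|\zeta|,\qquad|\theta'|\le\ve,\qquad|\psi|^2\le3R\|\psi\|_*^2 .
\]
Hence, with $C$ independent of $\gamma$,
\[
|\zeta_\pm|^2\le C\big(|\phi(z)|^2+\ve^2a^2+R\|\psi\|_*^2+\gamma^2|\zeta|^2\big).
\]
Average over each interval, add the two results, and absorb the last term. After multiplying by $\ve$ we obtain
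\[
\ve|\zeta|^2\le C\gamma^{-1}\ve^2\|\phi\|^2_{L^2(I)}+C\ve^3a^2+C\gamma\|\psi\|_*^2 .
\]
Insert this in \eqref{eq:almost}, and fix $\gamma$ so small that the term $C\gamma\|\psi\|_*^2$ is absorbed. With the bound on $a$ in \eqref{eq:split}, this proves \eqref{eq:1d}. \qed

\section{Uniform error estimates}

We prove Theorem \ref{thm:limit}. Put $e=e_0+\ve^K$. The difference $\phi=u^\ve-U$ solves
\begin{equation}\label{eq:error}
(\partial_t-\Delta)\phi=-\ve^{-2}\big(f(U+\phi)-f(U)\big)-\cN(U).
\end{equation}
The solution continues as long as it stays bounded. While $|\phi|\le2$, Kato's inequality gives
\[
(\partial_t-\Delta)|\phi|\le C_2\ve^{-2}|\phi|+C\ve^K.
\]
Fix $\kappa\in(0,1]$ with $e^{C_2\kappa}\le3/2$, and let $\tau=\kappa\ve^2$. By comparison,
\[
|\phi(t+s)|\le\tfrac32\,e^{s\Delta}|\phi(t)|+C\ve^{K+2}\qquad(0\le s\le\tau).
\]
Taking $t=0$, we see that the solution exists on $[0,\tau]$ and satisfies $|\phi|<2$ and $\|\phi\|_{L^2}\le Ce$ there. Taking $s=\tau$ and using the smoothing of the heat semigroup, we get
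\begin{equation}\label{eq:smoothing}
\|\phi(t)\|_{L^\infty}\le C\ve^{-m/2}\|\phi(t-\tau)\|_{L^2}+C\ve^{K+2}\qquad(t\ge\tau),
\end{equation}
as long as $|\phi|\le2$. In particular $\|\phi(\tau)\|_{L^\infty}\le\ve^2/2$ if $c_0$ and $\ve_0$ are small.

Let $T^*\le T$ be maximal such that $\|\phi\|_{L^\infty}\le\ve^2$ on $[\tau,T^*)$. On this interval,
\[
\ve^{-2}|f(U+\phi)-f(U)-H(U)\phi|\le C|\phi|.
\]
Test \eqref{eq:error} with $\phi$ and apply Theorem \ref{thm:spectral} to get
\[
\frac d{dt}\|\phi\|_{L^2}^2\le C\|\phi\|_{L^2}^2+C\ve^{2K}.
\]
Thus $\|\phi\|_{L^2}\le Ce$ on $[0,T^*)$, with $C$ independent of $c_0$. By \eqref{eq:smoothing},
\[
\|\phi\|_{L^\infty}\le C\ve^{-m/2}e\le C\big(c_0+\ve^{K-2-m/2}\big)\ve^2\le\ve^2/2
\]
on $[\tau,T^*)$, once $c_0$ and $\ve_0$ are small. Hence $T^*=T$, and the $L^2$ and $L^\infty$ bounds are proved.

For the derivatives, pass to the variables $(x/\ve,t/\ve^2)$. In these variables all derivatives of $U$ are bounded. By interior parabolic estimates, so are those of $u^\ve$ for $t/\ve^2\ge1/2$. Then \eqref{eq:error} is a linear system for $\phi$ with potential $\int_0^1H(U+s\phi)\,ds$, which is bounded with all derivatives. Its source is $O(\ve^{K+2})$ with all derivatives. Interior $L^2$ estimates on time intervals of length $1/2$ give $\ve^j\|\nabla^j\phi(t)\|_{L^2}\le C_je$ for $t\ge\ve^2$. The last assertion of the theorem follows from \eqref{eq:profile}. \qed

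\appendix
\section{}

\subsection{A linear transmission problem}

\begin{Lemma}\label{lem:transmission}
Let $g$ be a smooth section of $E_\pm$ over $\overline{Q_\pm}$, and let $\xi$ be a smooth section of $(E_-\oplus E_+)|_\Gamma$. Let $\beta$ and $\ell$ be smooth bilinear and linear forms on the subbundle $T_p\Lambda$. Then there are sections $v=(v^-,v^+)$, smooth on $\overline{Q_\pm}$, such that $\mathcal Jv=g$, $\zeta:=v|_\Gamma-\xi\in T_p\Lambda$, and
\[
\partial_\nu v^+\cdot\eta_+-\partial_\nu v^-\cdot\eta_-=\beta(\zeta,\eta)+\ell(\eta)\qquad\text{for all }\eta\in T_p\Lambda .
\]
\end{Lemma}

\begin{proof}
No initial value is prescribed, and we use this freedom to avoid compatibility conditions. By subtracting a section with suitable values and normal derivatives on $\Gamma$, we may assume $\xi=0$ and $\ell=0$.

Pull back by an isotopy of $\Omega$ which preserves the coordinates $(r,y)$ near $\Gamma$, so that the domains are fixed. Identify $E_\pm$ isometrically with bundles independent of $t$, and independent of $r$ near $\Gamma_0$. This changes only $\beta$ and the lower order terms of $\mathcal J$. The constraint becomes $v|_{\Gamma_0}\in B_t$ for a smooth family of subbundles $B_t$, with orthogonal projections $\Pi_t$.

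Fix a smooth positive measure on $\Omega$ equal to $dr\,dy$ near $\Gamma_0$. Let $\mathcal W_t$ be the space of piecewise $H^1$ sections with trace in $B_t$. The weak form of the problem is
\[
v(t)\in\mathcal W_t,\qquad(\partial_tv,\varphi)+a_t(v,\varphi)=(g,\varphi)\quad\text{for all }\varphi\in\mathcal W_t .
\]
Here $a_t$ is the sum of the Dirichlet form of the pulled back metric, lower order terms, and $\int_{\Gamma_0}\beta(v,\varphi)$. By the trace inequality,
\begin{equation}\label{eq:garding}
a_t(v,v)\ge c\|v\|_{H^1}^2-C\|v\|_{L^2}^2 .
\end{equation}
Extend all data smoothly to a slightly larger time interval, in such a way that $g$ vanishes near its left end.

Let $O_t(y)$ solve $\dot O=(\dot\Pi\Pi-\Pi\dot\Pi)O$ with $O_0=I$. It is orthogonal and maps $B_0$ onto $B_t$. Folding the two sides of the interface together as in \cite{W2}, define $\mathcal R_t$ by applying $O_{t\chi(2r/\delta)}(y)$ to the pair $(v^-(-r,y),v^+(r,y))$ for $0<r<\delta$, and as the identity elsewhere. This operator is unitary on $L^2$, is smooth in $t$, and maps $\mathcal W_0$ isomorphically onto $\mathcal W_t$. Substituting $v=\mathcal R_t\tilde v$ and $\varphi=\mathcal R_t\tilde\varphi$ gives a problem of the same form on the fixed space $\mathcal W_0$. Its forms are smooth in $t$ and satisfy \eqref{eq:garding}.

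By Lions' theorem \cite[Chapter 3]{LM}, a problem with bounded forms satisfying \eqref{eq:garding}, a source in $L^2_t\mathcal W_0'$ and zero initial value has a unique solution in $L^2_t\mathcal W_0\cap H^1_t\mathcal W_0'$, depending continuously on the source. Our solution vanishes near the initial time. Difference quotients in $t$ therefore give $\tilde v\in C^\infty([0,T];\mathcal W_0)$.

At a fixed time, the folded section $\partial_t^j\tilde v$ solves a strongly elliptic system with smooth coefficients near $r=0$. It has Dirichlet conditions for the components orthogonal to $B_0$, and natural conditions for the others. The data involve $\partial_t^{j+1}\tilde v$ and lower time derivatives. Boundary and interior elliptic regularity, with induction on $j$, show that if all time derivatives lie in $H^k$, then they all lie in $H^{k+1}$. Hence $v$ is smooth.
\end{proof}

\subsection{Proof of Theorem \ref{thm:examples}(i)}
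Let $F\in\mathcal F$, so that $F\ge c\min\{\dist(\cdot,\Sigma)^2,1\}$. We minimize $\mathcal E(\gamma)=\int_\R(\frac12|\gamma'|^2+F(\gamma))$ among curves with $\dist(\gamma(z),\Sigma_\pm)\to0$ as $z\to\pm\infty$. Put $D=\dist(\Sigma_-,\Sigma_+)$. The existence argument is standard. For point wells, generic nondegeneracy goes back to Schatzman \cite{Sc}.

\smallskip
\emph{Existence and decay.}
Translate a minimizing sequence $\gamma_j$ so that $\dist(\gamma_j(0),\Sigma_-)=D/2$. A subsequence converges locally uniformly to a curve $\theta$ with $0<\mathcal E(\theta)\le\inf\mathcal E$. At each end, $\theta$ approaches one of the wells. Suppose that it approached $\Sigma_-$ at $+\infty$. For large $R$, we could then replace $\gamma_j|_{(-\infty,R]}$ by a short segment from $\Sigma_-$ and save nearly $\mathcal E(\theta)$, which is impossible. The other end is treated in the same way. So $\theta$ is a minimizer.

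Every minimizer satisfies $\theta''=f(\theta)$, $|\theta'|^2=2F(\theta)$ and (A3). Near $\Sigma$ we have $|f|^2\ge cF$ and $H\ge-C\dist(\cdot,\Sigma)$. Hence, in a fixed neighborhood of $\Sigma$,
\begin{equation}\label{eq:decay}
(F(\theta))''=|f(\theta)|^2+H(\theta)\theta'\cdot\theta'\ge\tfrac c2F(\theta).
\end{equation}
By the maximum principle, $F(\theta)$ and $\theta'$ decay exponentially. So $\theta$ has limits $p_\pm$, and (A1) holds with $\Lambda=\{p\}$. Call $F$ \emph{good} if, for each minimizer, the only bounded Jacobi fields are the multiples of $\theta'$. We must show that good potentials form a dense open set.

\smallskip
\emph{Density.}
Fix a minimizer $\theta$. It avoids $\Sigma$ by uniqueness for the differential equation, so $\theta'$ never vanishes. It is injective, since otherwise a loop could be removed. Its image $\mathcal C$ is thus a properly embedded curve in $\R^N\setminus\Sigma$. Choose a smooth function on $\R^N\setminus\Sigma$ which equals $\dist(\cdot,\mathcal C)^2$ near $\mathcal C$ and is positive off $\mathcal C$. Multiply it by a nonnegative function in $C_c^\infty(\R^N\setminus\Sigma)$ which is positive on $\{\dist(\cdot,\Sigma_-)=D/2\}$. Call the product $G$. We claim that $F+sG$ is good for every $s>0$.

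The curve $\theta$ is a minimizer for $F+sG$. Any other minimizer for $F+sG$ is one for $F$, and $G$ vanishes along it. It therefore shares an arc with $\mathcal C$, traversed with the same speed. By uniqueness and the conditions at infinity, it is a translate of $\theta$.

Let $\phi$ be a bounded Jacobi field of $\theta$ for $F+sG$. By Lemma \ref{lem:jacobi}, which uses only (A1), we may integrate by parts to obtain
\[
\int_\R\big(|\phi'|^2+H(\theta)\phi\cdot\phi\big)dz+s\int_\R D^2G(\theta)[\phi,\phi]\,dz=0 .
\]
The first integral is nonnegative by (A3) and a cutoff, and the second integrand is nonnegative. Hence $\phi=a(z)\theta'$ on some interval. The Wronskian $\phi'\cdot\theta'-\phi\cdot\theta''$ is constant and tends to zero at infinity. On that interval it equals $a'|\theta'|^2$. So $a$ is constant, and $\phi=a\theta'$ everywhere.

\smallskip
\emph{Openness.}
Let $F$ be good, and suppose that $F_j\to F$ in $\mathcal F$ are not good. Choose minimizers $\theta_j$ for $F_j$ with at least two independent bounded Jacobi fields. Since $F_j-F$ vanishes with its gradient on $\Sigma$, we have $F_j/F\to1$ uniformly off $\Sigma$. So $\theta_j$ is a minimizing sequence for $F$. After translation, a subsequence converges locally uniformly to a minimizer $\theta$ for $F$.

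No energy is lost in this limit. Hence, for a fixed large $R$ and all large $j$, the curve $\theta_j$ stays close to $\Sigma$ for $|z|\ge R$. Inequality \eqref{eq:decay} holds there uniformly in $j$, and it gives $D^2F_j(\theta_j)\ge-Ce^{-\alpha|z|}$. Choose bounded Jacobi fields $\psi_j$ of $\theta_j$ with $\|\psi_j\|_*=1$, orthogonal to $\theta'$ in $L^2(-1,1)$. They satisfy $\int(|\psi_j'|^2+D^2F_j(\theta_j)[\psi_j,\psi_j])=0$. Lemma \ref{lem:compact} yields a nonzero bounded Jacobi field of $\theta$ orthogonal to $\theta'$ in $L^2(-1,1)$. This contradicts the assumption that $F$ is good. \qed

\subsection{Proof of Theorem \ref{thm:examples}(ii)}
In all four cases the orbits are straight segments, parametrized by a scalar heteroclinic orbit, so (A1) is clear.

In (a)--(c), $L$ splits into scalar operators $-\partial_z^2+\kappa$. Suppose that one of them has a positive bounded solution $\varphi_0$. Then
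\[
\int(\varphi'^2+\kappa\varphi^2)=\int\varphi_0^2\big((\varphi/\varphi_0)'\big)^2\ge0\qquad(\varphi\in C_c^\infty).
\]
Every bounded solution is a multiple of $\varphi_0$, since their Wronskian vanishes at infinity by Lemma \ref{lem:jacobi}. If instead $\inf\kappa>0$, the operator is positive and has no nonzero bounded solution. So it suffices to list these operators and count dimensions.

\smallskip
(a) Here $\theta=A(I-2s\,e\otimes e)$ with $s=(1+e^{-\sqrt2z})^{-1}$. By \cite[Section 4.2]{FLWZ}, the potentials $\kappa$ are
\[
\frac{s'''}{s'},\qquad\frac{s''}s,\qquad\frac{(1-s)''}{1-s},\qquad0,\qquad2,
\]
with multiplicities $1$, $n-1$, $n-1$, $\frac12(n-1)(n-2)$ and $\frac12n(n-1)$. Thus $\dim\cK_p=1+\frac12(n-1)(n+2)$. This equals $1+\dim\Lambda$, because $\Lambda\cong O^-(n)\times\mathbb{RP}^{n-1}$.

\smallskip
(b) Here $\theta=s(z)e$, where $s''=W'(s)$ and $s$ increases from $a$ to $b$. In the direction $e$ we have $\kappa=W''(s)$, with solution $s'$. On $e^\perp$ we have $\kappa=W'(s)/s$, with solution $s$. So $\dim\cK_p=N=1+\dim\Lambda$.

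\smallskip
(c) Here $\theta=s(z)(e\otimes e-\frac13I)$, where $s''=as-\frac b3s^2+\frac{2c}3s^3$ and $s$ increases from $0$ to $b/(3c)$. In the direction of the orbit, $s'$ is a solution. On the matrices $e\otimes l+l\otimes e$ with $l\perp e$, we have $\kappa=a-\frac b3s+\frac{2c}3s^2$, with solution $s$. On the remaining two dimensions, $\kappa=a+\frac{2b}3s+\frac{2c}3s^2\ge a$. So $\dim\cK_p=3=1+\dim\Lambda$.

\smallskip
(d) For $p\in\Lambda$ put $e=(p_+-p_-)/D$ and $\theta=p_-+s(z)e$. Here $s$ is the heteroclinic orbit from $0$ to $D$ for the potential $g(\min\{s,D-s\}^2)$, with $s(0)=D/2$. Note that $s''(0)=0$. Any competitor crosses the two tubes around $\Sigma_\pm$ and the gap between them. So $\mathcal E(\gamma)\ge\int\sqrt{2F(\gamma)}\,|\gamma'|$ shows that $\theta$ is minimal, as in \cite[Theorem 2.1]{LPW}. This gives (A3).

For $(q,\tilde e)$ near $(p_-,e)$ in the unit normal bundle of $\Sigma_-$, the curve $q+s(z)\tilde e$ solves the equation for $z\le0$. Its variations in $(q,\tilde e)$, together with $\theta'$, give $N$ independent Jacobi fields bounded on $z\le0$. There are no others, since the Wronskian is a symplectic form on the $2N$-dimensional solution space and vanishes on such fields. The same argument applies at $\Sigma_+$. So any $\phi\in\cK_p$ has the form
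\[
\phi=\zeta_-+s\dot e_-+a_-\theta'\quad(z\le0),\qquad\phi=\zeta_++(s-D)\dot e_++a_+\theta'\quad(z\ge0),
\]
where $(\zeta_\pm,\dot e_\pm)$ is tangent at $(p_\pm,e)$ to the unit normal bundle of $\Sigma_\pm$.

Continuity of $\phi'$ at $0$ gives $\dot e_-=\dot e_+=:\dot e$. Since $\zeta_\pm$ and $\dot e$ are orthogonal to $e$, continuity of $\phi$ gives $a_-=a_+$ and $\zeta_+-\zeta_-=D\dot e$. Thus $\zeta$ solves the linearization of the equations $P(q_\pm)(q_+-q_-)=0$. In other words, it lies in the kernel of the Hessian of $|q_+-q_-|^2$. By assumption $\zeta\in T_p\Lambda$, and so $\phi=J_\zeta+a_-\theta'$. This is (A2). \qed

\end{document}
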